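\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\prob}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\DeclareMathOperator{\Var}{Var}

\title{Growth, universality and Gaussian fluctuations\\ for $3D$ critical first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study first-passage percolation on $\Z^3$ when the distribution function $F$ of the edge weights satisfies $F(0)=p_c$. Let $T_n$ be the passage time from the origin to the boundary of $[-n,n]^3$, and let $a_k=F^{-1}(p_c+2^{-k})$. We prove that $T_n$ has order $\sum_{k\le\log_2n}a_k$, that its variance has order $\sum_{k\le\log_2n}a_k^2$, and that it is asymptotically Gaussian whenever the variance diverges. In particular, infinity is reached in finite time exactly when $\sum_ka_k<\infty$. We also prove universality: the mean and variance, divided by those for $0/1$ weights, converge to $I$ and $I^2$, where $I=\inf\{x>0:F(x)>p_c\}$. The moment assumptions are optimal. The planar proofs of such results rest on circuits. We replace circuits by an estimate on the number of places where large connected sets touch, which we derive from recent theorems of Feng and of Guo, Li and Zeng.
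\end{abstract}

\section{Introduction}

Give each nearest-neighbor edge $e$ of $\Z^3$ an independent label $\omega_e$, uniform on $(0,1)$. For a distribution function $F$ with $F(0^-)=0$, the weight of $e$ is $t_e=F^{-1}(\omega_e)$, where $F^{-1}(u)=\inf\{y:F(y)\ge u\}$. The passage time $T(A,A')$ between two vertex sets is the infimum of $\sum_{e\in\gamma}t_e$ over paths $\gamma$ from $A$ to $A'$. We write $|x|$ for the sup norm, $B(n)=\{x:|x|\le n\}$, $\partial B(n)=\{x:|x|=n\}$, and
\[
T_n=T(0,\partial B(n)).
\]
Throughout, the model is \emph{critical}: $F(0)=p_c$, the threshold of bond percolation on $\Z^3$. We put
\[
a_k=F^{-1}(p_c+2^{-k})\quad(k\ge2),\qquad \Sigma_q(n)=\sum_{k=2}^{\lfloor\log_2n\rfloor}a_k^q\quad(n\ge4).
\]
The numbers $a_k$ are positive and decrease to $I=\inf\{x>0:F(x)>p_c\}$. A superscript $\B$ refers to the Bernoulli weights $t^\B_e=\mathbf 1_{\{\omega_e>p_c\}}$.

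The planar version of this model is well understood. Chayes, Chayes and Durrett \cite{CCD} showed that Bernoulli passage times grow logarithmically, and Kesten and Zhang \cite{KZ} proved a central limit theorem when $I>0$. Zhang \cite{Zhang} found that for $I=0$ the passage time to infinity can be finite or infinite. Damron, Lam and Wang \cite{DLW} then showed that the mean and variance have orders $\Sigma_1(n)$ and $\Sigma_2(n)$, and extended the central limit theorem. On the triangular lattice, Yao \cite{Yao1,Yao2} computed the exact constants for Bernoulli weights. Damron, Hanson and Lam \cite{DHL} proved that for general weights these constants are multiplied by $I$ and $I^2$.

All of these proofs use circuits. A closed circuit forces a path to pay, and an open circuit lets any two paths that cross it be joined for free. In three dimensions an open circuit separates nothing, and little has been published. Chayes \cite{Chayes} showed that passage times to distance $n$ are $o(n^\epsilon)$ for every $\epsilon>0$, and Kesten \cite[Remark~3]{Kesten} noted that the argument gives $\exp(C\sqrt{\log n})$. We know of no earlier result in three dimensions that identifies the order of the mean or variance, or gives a limit law.

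We prove the three-dimensional counterparts of the theorems of \cite{CCD,KZ,DLW} and of the universality theorem of \cite{DHL}. Let $t_{\min}$ be the minimum of six independent copies of $t_e$.

\begin{thm}\label{thm:growth}
Let $F$ be any critical distribution on $\Z^3$.
\begin{enumerate}
\item[(a)] If $\sum_ka_k<\infty$, then $\lim_nT_n<\infty$ almost surely. If $\sum_ka_k=\infty$, then almost surely
\begin{equation}\label{eq:order}
c\le\liminf_{n\to\infty}\frac{T_n}{\Sigma_1(n)}\le\limsup_{n\to\infty}\frac{T_n}{\Sigma_1(n)}\le C,
\end{equation}
where $c,C\in(0,\infty)$ do not depend on $F$.
\item[(b)] One has $\E T^\B_n\asymp\log n$ and
\begin{equation}\label{eq:univ}
\lim_{n\to\infty}\frac{T_n}{\E T_n^\B}=I\quad\text{almost surely}.
\end{equation}
\item[(c)] If $\E t_{\min}<\infty$, then $\E T_n\asymp\Sigma_1(n)$ and $\E T_n/\E T_n^\B\to I$. If also $\sum_ka_k=\infty$, then $T_n/\E T_n\to1$ almost surely.
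\end{enumerate}
\end{thm}

\begin{thm}\label{thm:fluct}
Suppose that $\E t_{\min}^2<\infty$. Then
\begin{equation}\label{eq:var}
\Var T_n\asymp\Sigma_2(n)\qquad\text{and}\qquad\lim_{n\to\infty}\frac{\Var T_n}{\Var T_n^\B}=I^2.
\end{equation}
If $\sum_ka_k^2<\infty$, then $T_n-\E T_n$ converges in $L^2$. If $\sum_ka_k^2=\infty$, then
\begin{equation}\label{eq:clt}
\frac{T_n-\E T_n}{\sqrt{\Var T_n}}\Rightarrow N(0,1).
\end{equation}
\end{thm}

\begin{cor}\label{cor:p2p}
Suppose that $\E t_{\min}^2<\infty$, and let $|x|\to\infty$. Then $\E T(0,x)=2\E T_{|x|}+O(1)$. If $\sum_ka_k^2=\infty$, then $\Var T(0,x)\sim2\Var T_{|x|}$, and $T(0,x)$ satisfies the central limit theorem \eqref{eq:clt}.
\end{cor}

\begin{rem}
\begin{enumerate}
\item Besides classical tools, we use two results from recent preprints, stated below as Theorems~\ref{thm:GLZ} and~\ref{thm:Feng}. The proof of the first in \cite{GLZ} quotes one estimate from a companion paper that its authors list as in preparation. Our results inherit this dependence.
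\item We do not prove that $\E T_n^\B/\log n$ converges. By \eqref{eq:univ}, if it converges to $\mu$, then the time constant $\lim_nT_n/\log n$ exists and equals $I\mu$ for every critical $F$. The same reduction applies to the variance.
\item The moment conditions cannot be weakened, because $T_n$ is at least the minimum of the six weights at the origin.
\item Zhang's example $F(x)=p_c+\exp(-x^{-s})$, for small $x>0$, has $a_k\asymp k^{-1/s}$. Infinity is reached in finite time exactly when $s<1$. If $\E t_{\min}^2<\infty$, the variance diverges exactly when $s\ge2$.
\end{enumerate}
\end{rem}

\paragraph{Question:} Do Theorems~\ref{thm:growth} and~\ref{thm:fluct} hold in dimensions four and five? Our proof needs critical clusters to hit every long curve with positive probability, and this is not expected in dimension five.

\bigskip
Constants $c,C\in(0,\infty)$ may change from line to line, while numbered constants are fixed. They do not depend on $F$ before Proposition~\ref{prop:glue}. From there on they may, unless called absolute. We write $f\asymp g$ if $cg\le f\le Cg$.

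\subsection{Sketch of proofs}

\subsubsection{Sketch of Theorem~\ref{thm:growth}}

The lower bounds hold because each dyadic annulus contains a closed separating surface with probability bounded below.

For the upper bounds, we show that a path can be as economical as a Bernoulli geodesic while using only closed edges of low weight. This is also the plan of \cite{DHL}, where it is carried out with the good circuits of \cite{KSZ}. Our substitute is Lemma~\ref{lem:one}. It says that if two connected sets of diameter $r$ touch, then with high probability the open cluster of one touches the other along $r^{c}$ edges. The proof is a recursion over scales, in which Feng's inequality lets us treat a random open path as if it were fixed.

Among $r^c$ closed edges, one will have label at most $p_c+r^{-c/2}$. So once the first-passage ball has diameter $r$, it reduces its Bernoulli distance to the target by one in each time interval of length $F^{-1}(p_c+r^{-c/2})$. This is Proposition~\ref{prop:compare}. It gives both the upper bound in \eqref{eq:order} and \eqref{eq:univ}.

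\subsubsection{Sketch of Theorem~\ref{thm:fluct}}

We show that passage times across adjacent annuli add up, with an error at radius $2^j$ of order $a_{\lfloor cj\rfloor}$. To join the ball grown from inside to the ball grown from outside, we let both run until they enter the same large open cluster.

The difficulty is that the boundary of a first-passage ball is biased toward heavy edges. The ball may also come very close to the cluster without entering it. Lemma~\ref{lem:two} deals with both problems. It shows that two large connected sets of any shape remain connected with positive probability after all but a polynomially small fraction of the boundary edges of \emph{both} are removed. The ball therefore has a fixed chance of success in each short time interval (Proposition~\ref{prop:glue}). The fluctuation results then follow by splitting into independent blocks and using martingales over annuli, in the spirit of \cite{KZ}.

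\section{Preliminaries}

An edge is \emph{open} if $\omega_e\le p_c$, that is, if $t_e=0$, and \emph{closed} otherwise. We call this its \emph{state}. A \emph{connected} set is a vertex set that is connected in the lattice, regardless of states. Distances and diameters use the sup norm, and radii are rounded down.

We write $B(x,r)=x+B(r)$, and $U^{+r}$ for the set of vertices within distance $r$ of $U$. An edge \emph{touches} $S$ if it has an endpoint in $S$, and $\Delta S$ is the set of edges with exactly one endpoint in $S$. The notation ``$S\lr K$ in $U$'' means that an open path with all its vertices in $U$ joins $S$ to $K$. For the Harris and BK inequalities, see \cite{Grimmett}. Let
\[
\pi(n)=\prob(0\lr\partial B(n)),\qquad W(r,R)=\prob(B(r)\lr\partial B(R)).
\]

\begin{thm}[Guo, Li and Zeng {\cite[Theorem~1.1]{GLZ}}]\label{thm:GLZ}
For critical bond percolation on $\Z^3$, there are $0<\kappa\le\lambda<1$ such that for $1\le r\le R$,
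\begin{equation}\label{eq:arm}
c(r/R)^{\lambda}\le\frac{\pi(R)}{\pi(r)}\asymp W(r,R)\le C(r/R)^\kappa.
\end{equation}
Moreover, there is $K_0<\infty$ such that for $n\ge1$ and $n\le|x|\le2n$,
\begin{equation}\label{eq:twopt}
\prob(0\lr x\text{ in }B(K_0n))\asymp\pi(n)^2.
\end{equation}
\end{thm}

The second input is a path version of the gluing inequality conjectured by Kozma and Nitzan \cite{KN}.

\begin{thm}[Feng {\cite[Theorem~2]{Feng}}]\label{thm:Feng}
Let $\Q$ be independent bond percolation, with arbitrary edge parameters, on a finite graph that may have parallel edges. Let $o$ be a vertex, and let $A,S$ be vertex sets with $o\notin A$ and $\Q(o\lr A)>0$. Then
\[
\Q(o\nlr S\mid o\lr A)\le\max_\gamma\Q(\gamma\nlr S)^{1/3}.
\]
The maximum is over deterministic self-avoiding paths $\gamma$ from $o$, stopped at their first vertex in $A$ and viewed as vertex sets.
\end{thm}

We need two consequences of Theorem~\ref{thm:GLZ}.

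\begin{lem}\label{lem:block}
For each $m\ge1$ there is $c(m)>0$ such that $\prob(B(R)\nlr\partial B(R+w))\ge c(m)$ for all integers $w\ge1$ and $0\le R\le mw$.
\end{lem}
\begin{proof}
By \eqref{eq:arm}, there is an integer $L$ with $W(s,Ls)\le1/2$ for all $s\ge1$. If $w<L$, it suffices to close the boundedly many edges of $\Delta B(R)$. Otherwise put $s=\lfloor w/L\rfloor$, and cover $B(R)$ by at most $C(m)$ boxes $B(z,s)$ with $z\in B(R)$. By the Harris inequality, with probability at least $2^{-C(m)}$ no $B(z,s)$ is joined to $\partial B(z,Ls)$. On this event $B(R)\nlr\partial B(R+w)$.
\end{proof}

The next lemma is a second moment computation, similar to the path-hitting estimates in \cite[Section~2]{GLZ}. It is where $\lambda<1$ is used.

\begin{lem}\label{lem:curves}
There are $\Lambda\ge1$ and $c_1>0$ with the following property. Let $m\ge1$ and $r\ge100m$, and let $S,K\subseteq B(r)$ be connected sets of diameter at least $r/m$. With probability at least $c_1m^{-4}$, the box $B(\Lambda r)$ contains an open path from $S$ to $K$ of diameter at least $r/(5m)$.
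\end{lem}
\begin{proof}
Put $\ell=\lfloor r/(100m)\rfloor$, and choose $x\in S$ and $y\in K$ with $|x-y|\ge50\ell$. For $0\le i\le\ell$, choose $x_i\in S$ with $|x_i-x|=i$ and $y_i\in K$ with $|y_i-y|=i$. Let $\Lambda=2K_0+1$, and let $Z$ count the pairs $(i,j)$ with $x_i\lr y_j$ in $B(\Lambda r)$. Any such connection has diameter at least $48\ell\ge r/(5m)$. By \eqref{eq:twopt}, $\E Z\ge c\ell^2\pi(2r)^2$.

Let $E_i=\{x_i\lr\partial B(x,20\ell)\}$. For $i\ne i'$, put $s=|x_i-x_{i'}|\ge|i-i'|$. On $E_i\cap E_{i'}$, both points have arms to distance $s/3$, and $B(x_i,2s)\lr\partial B(x_i,10\ell)$. These three events depend on disjoint sets of edges, so \eqref{eq:arm} gives
\[
\prob(E_i\cap E_{i'})\le\pi(s/3)^2\,W(2s,10\ell)\le C\pi(|i-i'|)\pi(\ell).
\]
The final bound also holds for $i=i'$. Since $\lambda<1$, we have $\sum_{s\le\ell}\pi(s)\le C\ell\pi(\ell)$. Hence $\sum_{i,i'}\prob(E_i\cap E_{i'})\le C\ell^2\pi(\ell)^2$.

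The same bound holds around $y$, and the boxes $B(x,20\ell)$ and $B(y,20\ell)$ are disjoint. Thus $\E Z^2\le C\ell^4\pi(\ell)^4$, and
\[
\prob(Z>0)\ge\frac{(\E Z)^2}{\E Z^2}\ge c\left(\frac{\pi(2r)}{\pi(\ell)}\right)^4\ge cm^{-4}.\qedhere
\]
\end{proof}

We finish with two facts about first-passage balls. Let $G$ be a finite induced subgraph of $\Z^3$ and let $A\subseteq G$. Write $S_s$ for the set of vertices whose passage time from $A$, within $G$, is at most $s$. Each $S_s$ is a union of open clusters of $G$, and it is connected if $A$ is.

\begin{lem}\label{lem:markov}
Let $\sigma<\infty$ be the first time $s$ at which $S_s$ belongs to a given increasing family of sets, and fix $u\ge0$. Given $S_{\sigma+u}=S$ and the labels of the edges touching $S$, the other labels are i.i.d.\ uniform.
\end{lem}
\begin{proof}
Suppose that $S_{\sigma+u}=S$. A path from $A$ that leaves $S$ has spent more than $\sigma+u$ on reaching its first vertex outside $S$, and until then it uses only edges touching $S$. Changing the other labels therefore changes none of the balls up to time $\sigma+u$. So $\{S_{\sigma+u}=S\}$ depends only on the labels of edges touching $S$.
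\end{proof}

The second fact is a sprinkling argument of the kind used in \cite{GM}.

\begin{lem}\label{lem:absorb}
Let $\cR$ be a union of open clusters of $G$ that is determined by the states of the edges and by independent extra randomness. Let $0<\epsilon\le1/4$, let $b=F^{-1}(p_c+\epsilon)$, and let $\nu\ge1$ be an integer. With probability at least $1-e^{-\epsilon\nu}$, the following holds for all $s\ge0$: if $S_s\cap\cR=\emptyset$ and at least $\nu$ edges join $S_s$ to $\cR$, then $S_{s+b}\cap\cR\ne\emptyset$.
\end{lem}
\begin{proof}
Condition on $\cR$, on all states, and on all labels except those of $\Delta\cR$. The edges of $\Delta\cR$ in $G$ are closed, and their labels are i.i.d.\ uniform on $(p_c,1)$. We may assume that $A\cap\cR=\emptyset$ and that there are at least $\nu$ such edges.

Rank these edges by the passage time, within $G\setminus\cR$, from $A$ to their endpoint outside $\cR$. The ranking is determined by the conditioning. So with probability at least $1-(1-\epsilon)^\nu$, one of the first $\nu$ edges has weight at most $b$. If $S_s$ misses $\cR$ and is joined to it by $\nu$ edges, then the outer endpoints of the first $\nu$ edges all lie in $S_s$. The conclusion follows.
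\end{proof}

\section{Construction of low-weight connections}

\subsection{Contacts between connected sets}

For $\delta\in(0,1)$, let $\prob^S_\delta$ be independent percolation with parameter $\delta$ on $\Delta S$ and parameter $p_c$ elsewhere. Let $\prob_\delta^{S,K}$ have parameter $\delta$ on $\Delta S\cup\Delta K$ and $p_c$ elsewhere. For an integer $r\ge1$, define
\[
f_\delta(r)=\sup\,\prob_\delta^S(\gamma\nlr S\text{ in }B(x,r)).
\]
The supremum is over disjoint connected sets $\gamma,S$ of diameter at least $r$, and vertices $x\in\gamma$ that have a neighbor in $S$. The function $f_\delta$ is nonincreasing, and $f_\delta(1)\le1-\delta$.

\begin{lem}\label{lem:transfer}
Let $\gamma,S$ be disjoint connected sets of diameter at least $r$. Let $U$ be finite, let $V=U^{+r}$, and let $\hat S$ be the set of vertices of $U\setminus S$ that have a neighbor in $S$. Let $\Q$ be a product measure that agrees with $\prob^S_\delta$ on the edges inside $B(x,r)$ for every $x\in\hat S$. Then
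\begin{equation}\label{eq:transfer1}
\Q(\gamma\lr\hat S\text{ in }V,\ \gamma\nlr S\text{ in }V)\le f_\delta(r)^{1/3}\,\Q(\gamma\lr\hat S\text{ in }V).
\end{equation}
If $\Q'$ is a product measure that agrees with $\Q$ on the edges not touching $S$, then
\begin{equation}\label{eq:transfer2}
\Q(\gamma\lr S\text{ in }V)\ge\bigl(1-f_\delta(r)^{1/3}\bigr)\,\Q'(\gamma\lr S\text{ in }U).
\end{equation}
\end{lem}
\begin{proof}
If $\gamma$ meets $\hat S$, then \eqref{eq:transfer1} follows from the definition of $f_\delta$. Otherwise we may assume that $\Q(\gamma\lr\hat S\text{ in }V)>0$. In the graph induced on $V$, contract $\gamma\cap V$ to a single vertex $o$.

Let $\gamma'$ be a path from $o$ to some $x\in\hat S$. If $\gamma'$ meets $S$, then $\Q(\gamma'\nlr S)=0$. If not, then $\gamma\cup\gamma'$ is a connected set of diameter at least $r$ that contains $x$ and is disjoint from $S$. As $B(x,r)\subseteq V$, this gives $\Q(\gamma'\nlr S)\le f_\delta(r)$ in the contracted graph. Theorem~\ref{thm:Feng} now yields \eqref{eq:transfer1}.

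An open path in $U$ from $\gamma$ to $S$, stopped just before it first enters $S$, ends in $\hat S$ and uses no edge touching $S$. Hence $\Q(\gamma\lr\hat S\text{ in }V)\ge\Q'(\gamma\lr S\text{ in }U)$, and \eqref{eq:transfer2} follows.
\end{proof}

\begin{lem}\label{lem:one}
There is $\alpha\in(0,\kappa/10]$ such that $f_\delta(r)\le Cr^{-\alpha}$ whenever $\delta\ge r^{-\alpha}$.
\end{lem}
\begin{proof}
We first show that for some integer $L$ and some $c_0>0$,
\begin{equation}\label{eq:recursion}
f_\delta(L^{3k+3}r)\le\exp\bigl(-c_0k\,(1-f_\delta(r))\bigr)\qquad\text{for all }k,r\ge1.
\end{equation}
Let $\gamma,S,x$ be as in the definition of the left side. For $1\le i\le k$, put
\[
\rho_i=L^{3i}r,\qquad U_i=B(x,L\rho_i)\setminus B(x,\rho_i/L).
\]
Both $\gamma$ and $S$ contain paths from $\partial B(x,\rho_i)$ to $\partial B(x,2\rho_i)$ that stay between these two boundaries. If $L\ge\max\{2\Lambda,100\}$, then Lemma~\ref{lem:curves} joins these two paths in $B(x,L\rho_i)$ with probability at least $c_1/16$. A connection that visits $B(x,\rho_i/L)$ has probability at most $W(\rho_i/L,\rho_i)\le CL^{-\kappa}$. So for $L$ large,
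\[
\prob(\gamma\lr S\text{ in }U_i)\ge c_1/32.
\]
By \eqref{eq:transfer2} and the inequality $1-u^{1/3}\ge(1-u)/3$,
\[
\prob_\delta^S(\gamma\lr S\text{ in }U_i^{+r})\ge c_0(1-f_\delta(r)),\qquad c_0=c_1/96.
\]
The sets $U_i^{+r}$ are disjoint and contained in $B(x,L^{3k+3}r)$. Independence gives \eqref{eq:recursion}.

Write $g=1-f_\delta$. Fix $k_0\ge4/c_0$ and put $L_1=L^{3k_0+3}$. Then \eqref{eq:recursion} gives
\[
g(L_1r)\ge1-e^{-4g(r)}\ge\min\{2g(r),3/4\}.
\]
Since $g(1)\ge\delta$, we obtain $g(r_1)\ge3/4$ for $r_1=L_1^{\lceil\log_2(1/\delta)\rceil}$.

If $\alpha\le1/(2\log_2L_1)$ and $\delta\ge r^{-\alpha}$, then $r_1\le L_1r^{1/2}$. Apply \eqref{eq:recursion} at $r_1$ with the largest $k$ such that $L^{3k+3}r_1\le r$. For large $r$, this gives $f_\delta(r)\le Cr^{-c}$, where $c$ does not depend on $\alpha$. It remains to decrease $\alpha$ below $c$ and $\kappa/10$.
\end{proof}

For the rest of the paper we fix this $\alpha$. For $r$ large enough that $r^{-\alpha/4}\le1/4$, we set
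\begin{equation}\label{eq:params}
\delta=r^{-\alpha/2},\qquad\epsilon=r^{-\alpha/4},\qquad b(r)=F^{-1}(p_c+\epsilon).
\end{equation}

The next lemma thins the boundaries of both sets. No separation between the sets is assumed.

\begin{lem}\label{lem:two}
There is $c_2\in(0,1)$ such that the following holds for all large $r$ and all $1\le m\le r^{\alpha/20}$. Let $S,K$ be disjoint connected sets, each containing a connected subset of $B(r)$ of diameter at least $r/m$. Then
\[
\prob_\delta^{S,K}(S\lr K\text{ in }B(3\Lambda r))\ge c_2m^{-4}.
\]
\end{lem}
\begin{proof}
Put $\rho=\lceil r^{1/2}\rceil$. Since $\delta\ge\rho^{-\alpha}$, Lemma~\ref{lem:one} gives $f_\delta(\rho)\le1/8$ for large $r$. Call a vertex of $B(2\Lambda r)$ \emph{narrow} if it is within distance $\rho$ of both $S$ and $K$. Let $\mathcal N$ be a maximal set of narrow vertices whose pairwise distances exceed $4\Lambda\rho$.

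\emph{Case 1: $\#\mathcal N\ge\delta^{-2}$.} For $x\in\mathcal N$, both $S$ and $K$ contain connected subsets of $B(x,2\rho)$ of diameter at least $\rho$. By Lemma~\ref{lem:curves}, $\prob(S\lr K\text{ in }B(x,2\Lambda\rho))\ge c$.

We can obtain $\prob_\delta^{S,K}$ from $\prob$ by keeping each open edge of $\Delta S\cup\Delta K$ with probability $\delta/p_c$. A shortest open path from $S$ to $K$ in $B(x,2\Lambda\rho)$ uses at most two such edges. Hence
\[
\prob^{S,K}_\delta(S\lr K\text{ in }B(x,2\Lambda\rho))\ge c\delta^2.
\]
These boxes are disjoint and lie in $B(3\Lambda r)$. With probability at least $1-e^{-c}$, one of them contains a connection.

\emph{Case 2: $\#\mathcal N<\delta^{-2}$.} Let
\[
U=B(\Lambda r)\setminus\bigcup_{x\in\mathcal N}B(x,5\Lambda\rho).
\]
By maximality of $\mathcal N$, the set $U^{+\rho}$ contains no narrow vertex. The probability that an open path of diameter at least $r/(5m)$ meets one of the removed boxes is at most
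\[
\delta^{-2}\,W\bigl(5\Lambda\rho,\,r/(10m)\bigr)\le Cmr^{\alpha-\kappa/2}.
\]
Since $m^5\le r^{\alpha/4}$ and $\alpha\le\kappa/10$, this is at most $c_1m^{-4}/2$ for large $r$. Lemma~\ref{lem:curves} then gives $\prob(S\lr K\text{ in }U)\ge c_1m^{-4}/2$.

We now apply \eqref{eq:transfer2} twice at scale $\rho$. Thinning $\Delta K$ first, with $\Q=\prob_\delta^K$ and $\Q'=\prob$, gives
\[
\prob_\delta^K(S\lr K\text{ in }U^{+\rho})\ge c_1m^{-4}/4.
\]
Next we thin $\Delta S$, with $\gamma=K$, $\Q=\prob_\delta^{S,K}$, $\Q'=\prob_\delta^K$, and $U^{+\rho}$ in place of $U$. If $x\in U^{+\rho}$ has a neighbor in $S$, then $B(x,\rho)$ misses $K$, because $x$ is not narrow. So $\Q$ agrees with $\prob_\delta^S$ inside $B(x,\rho)$, as Lemma~\ref{lem:transfer} requires. We obtain $\prob_\delta^{S,K}(S\lr K\text{ in }U^{+2\rho})\ge c_1m^{-4}/8$.
\end{proof}

\subsection{Comparison with Bernoulli weights}

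\begin{prop}\label{prop:compare}
Let $r$ be large, let $0\le s\le r\le R$, and put $A=B(s)$ and $Y=\partial B(R)$. For every integer $M\ge1$,
\[
\prob\Bigl(T(A,Y)>T(A,\partial B(r))+b(r)\,T^\B(A,Y),\ \ T^\B(A,Y)\le M\Bigr)\le CMr^{-\alpha/3}.
\]
\end{prop}
\begin{proof}
We work in the graph $G=B(R)$, which does not change these passage times. Put $\sigma=T(A,\partial B(r))$, $b=b(r)$ and $\nu=\lfloor1/(2\delta)\rfloor$. Define
\[
S^k=S_{\sigma+kb},\qquad\ell_k=T^\B(S^k,Y),\qquad\cR_i=\{x\in G:T^\B(x,Y)\le i\}.
\]
Each $S^k$ is connected and has diameter at least $r$. Since it is a union of open clusters, $\ell_k=0$ exactly when $S^k$ meets $Y$. Call step $k$ \emph{thin} if $\ell_k\ge1$ and fewer than $\nu$ edges join $S^k$ to $\cR_{\ell_k-1}$. We claim that
\begin{equation}\label{eq:thin}
\prob(\text{step }k\text{ is thin})\le2f_\delta(r)^{1/3}.
\end{equation}

Condition on $S^k=S$, with $S\cap Y=\emptyset$, and on the labels of the edges touching $S$. By Lemma~\ref{lem:markov}, the other labels are i.i.d.\ uniform. Let $\cR_i'\subseteq\cR_i$ be the Bernoulli ball of radius $i$ around $Y$ in the graph $G\setminus S$. All edges of $\Delta S$ are closed, so $\ell_k-1$ is the first $i$ for which $\cR_i'$ is adjacent to $S$.

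Let $\gamma_0=Y$. For $i\ge1$, condition further on $\cR'_{i-1}$, assumed not adjacent to $S$, and let $\gamma_i$ consist of $\cR_{i-1}'$ and its neighbors in $G$. Then $\gamma_i$ is connected, contains $Y$, and is disjoint from $S$. The set $\cR_i'$ is the open cluster of $\gamma_i$ in $G\setminus S$. The edges that determine it, namely those of $G\setminus S$ not inside $\gamma_i$, still have their original law.

Mark each edge of $\Delta S$ independently with probability $\delta$. Treating marked edges as open produces $\prob^S_\delta$ on the relevant edges. Apply \eqref{eq:transfer1} with $\gamma=\gamma_i$ and $U=B(R)$; edges outside $B(R)$ play no role because $Y\subseteq\gamma_i$. Given that $\cR'_i$ is adjacent to $S$, the probability that no edge between them is marked is at most $f_\delta(r)^{1/3}$. If there are fewer than $\nu$ such edges, then none is marked with probability at least $1-\delta\nu\ge1/2$. Summing over the disjoint events $\{\ell_k-1=i\}$ proves \eqref{eq:thin}.

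Suppose now that no step $k<M$ is thin, and that the conclusion of Lemma~\ref{lem:absorb} holds for each $\cR_i$ with $i<M$. By Lemma~\ref{lem:one}, this fails with probability at most
\[
M\bigl(2f_\delta(r)^{1/3}+e^{-\epsilon\nu}\bigr)\le CMr^{-\alpha/3}.
\]
Whenever $k<M$ and $1\le\ell_k\le M$, the ball $S^{k+1}$ then meets $\cR_{\ell_k-1}$, so $\ell_{k+1}\le\ell_k-1$. Since $\ell_0\le T^\B(A,Y)$, on $\{T^\B(A,Y)\le M\}$ the ball meets $Y$ by time $\sigma+b\,T^\B(A,Y)$.
\end{proof}

\subsection{Gluing two balls}

Call a set \emph{$r$-large} if it contains a connected subset of $B(r)$ of diameter at least $r/100$. Let $\sigma_r(A)$ be the first time $s$ at which $\{x:T(A,x)\le s\}$ is $r$-large.

\begin{prop}\label{prop:glue}
Suppose that $\E t_e^\eta<\infty$ for some $\eta\in(0,1]$. For all large $r$ and all nonempty finite connected sets $A,A'$, the variable
\[
D=\bigl(T(A,A')-\sigma_r(A)-\sigma_r(A')\bigr)_+
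\]
satisfies $\|D\|_4\le C(b(r)+r^{-1})$.
\end{prop}
\begin{proof}
Write $b=b(r)$. The main task is to prove that
\begin{equation}\label{eq:tail}
\prob\bigl(D>2(m^5+1)b\bigr)\le Ce^{-cm}\qquad\text{for integers }100\le m\le r^{\alpha/20}.
\end{equation}
It suffices to prove this with passage times computed in a box $G$ containing $A$, $A'$ and $B(3\Lambda r)$, with constants independent of $G$. Indeed, the corresponding variables converge to $D$ as $G\uparrow\Z^3$.

\emph{Step 1: hubs.} A \emph{hub} is an open cluster of $G$ that contains an open path in $B(r)$ of diameter at least $r/m$. The box $B(r)$ contains at least $cm$ disjoint annuli with radii $\lceil r/m\rceil$ and $2\lceil r/m\rceil$. By \eqref{eq:arm}, each is crossed with probability at least $c$. Therefore
\begin{equation}\label{eq:hubexists}
\prob(\text{there is no hub})\le e^{-cm}.
\end{equation}
Next cover $B(r)$ by $Cm^3$ boxes $B(z,\rho)$, where $\rho=\lfloor r/(10m)\rfloor$. Each hub contains a crossing from some $B(z,\rho)$ to $\partial B(z,2\rho)$, and different hubs give disjoint crossings. By Lemma~\ref{lem:block} and the BK inequality, the number of disjoint crossings of one such annulus has a geometric tail. Hence
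\begin{equation}\label{eq:hubcount}
\E\,\#\{\text{hubs}\}\le Cm^3.
\end{equation}

\emph{Step 2: entering a given hub.} Put $q=c_2m^{-4}$ and $\nu=\lfloor q/(4\delta)\rfloor$. We claim that for every possible hub $K$ and every $k\ge0$,
\begin{equation}\label{eq:enter}
\prob\bigl(T(A,K)>\sigma_r(A)+(k+1)b\bigm|K\text{ is a hub}\bigr)\le(1-q/2)^k+(k+1)e^{-\epsilon\nu}.
\end{equation}
All probabilities in this step are conditional on $K$ being a hub. The labels in $H=G\setminus K$ are then i.i.d.\ uniform. They are independent of the labels on $\Delta K$, which are i.i.d.\ uniform on $(p_c,1)$.

We may assume that $A\cap K=\emptyset$. Grow the ball from $A$ in the graph $H$, and let $\sigma$ be the first time at which it is $r$-large. On the event in \eqref{eq:enter}, the ball in $G$ avoids $K$ up to time $\sigma_r(A)$, so $\sigma\le\sigma_r(A)$. Whether $\sigma$ is finite depends only on $A$ and $K$, so we may assume that it is.

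Let $S^k$ be the ball in $H$ at time $\sigma+kb$. Let $\Phi_k$ be the number of edges between $S^k$ and $K$, and put $u_k=\prob(\Phi_k<\nu)$. If $\Phi_k\ge\nu$, then with probability at least $1-e^{-\epsilon\nu}$ one of these edges has weight at most $b$, and so $T(A,K)\le\sigma+(k+1)b$. Thus \eqref{eq:enter} will follow from
\begin{equation}\label{eq:retry}
u_{k+1}\le(1-q/2)u_k+e^{-\epsilon\nu}.
\end{equation}

To prove \eqref{eq:retry}, mark each edge of $\Delta K$ with probability $\delta$, independently of everything else. Let $Y$ be the set of endpoints in $H$ of marked edges, and let $\cR$ be the open cluster of $Y$ in $H$. A ball in $H$ meets $\cR$ exactly when it meets $Y$. Define the event
\[
E=\{S^k\cap Y\ne\emptyset\}\cup\{\text{at least }\nu\text{ edges join }S^k\text{ to }\cR\}.
\]

Condition on $S^k=S$ and on the labels of the edges of $H$ touching $S$. Mark also the edges of $\Delta S\setminus\Delta K$, independently with probability $\delta$. By Lemma~\ref{lem:markov}, the marks and the states of the edges of $H\setminus S$ together have law $\prob^{S,K}_\delta$. By Lemma~\ref{lem:two}, they join $S$ to $K$ with probability at least $q$. In that case either $S$ meets $Y$, or a marked edge joins $S$ to $\cR$. The probability that this happens while $E$ fails is at most $\delta\nu$. So $E$ has conditional probability at least $q-\delta\nu$, and
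\[
\prob(\Phi_k<\nu,\ E^c)\le(1-q+\delta\nu)u_k.
\]
Lemma~\ref{lem:absorb}, applied in $H$, gives
\[
\prob(E,\ S^{k+1}\cap Y=\emptyset)\le e^{-\epsilon\nu}.
\]
Finally, the marks on $\Delta K$ are independent of $S^{k+1}$, so
\[
\prob(\Phi_{k+1}<\nu,\ S^{k+1}\cap Y\ne\emptyset)\le\delta\nu\,u_{k+1}\le\delta\nu\,u_k.
\]
Since $\Phi_k\le\Phi_{k+1}$, these three events cover $\{\Phi_{k+1}<\nu\}$. Adding the bounds and using $\delta\nu\le q/4$ proves \eqref{eq:retry}.

\emph{Step 3: the tail bound.} Travel within a hub is free, so $T(A,A')\le T(A,K)+T(A',K)$ for every hub $K$. Take $k=m^5$ in \eqref{eq:enter}, for both $A$ and $A'$. Because $m^5\le r^{\alpha/4}$, we have $\epsilon\nu\ge cm-1$. The right side of \eqref{eq:enter} is therefore at most $Ce^{-cm}$. Summing over $K$ with \eqref{eq:hubcount}, and adding \eqref{eq:hubexists}, gives \eqref{eq:tail}.

\emph{Step 4: the remaining event.} Let $w(i,h)$ be the total weight of the edges inside the square $B(r)\cap\{x_i=h\}$. Let
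\[
w^*=\max_{i,J}\,\min_{h\in J}\,w(i,h),
\]
where $1\le i\le3$ and $J$ ranges over the intervals of $\lceil r/100\rceil$ consecutive integers in $[-r,r]$. Every $r$-large set meets a square of weight at most $w^*$. Two such squares either intersect or both intersect a third one. Hence $D\le3w^*$.

Parallel squares have independent weights, and $\prob(w(i,h)>y)\le Cr^2y^{-\eta}$. So for $Cr^2y^{-\eta}\le1$,
\[
\prob(w^*>y)\le Cr\,(Cr^2y^{-\eta})^{r/100}.
\]
It follows that $\E D^8\le Cr^C$ for large $r$.

Let $m_*=\lfloor r^{\alpha/20}\rfloor$. By \eqref{eq:tail}, the event $\{D\le2(m_*^5+1)b\}$ contributes at most $Cb^4$ to $\E D^4$. By the Cauchy--Schwarz inequality, its complement contributes at most $Cr^Ce^{-cm_*}\le Cr^{-4}$.
\end{proof}

\section{Growth and universality of the passage time}

\subsection{Annulus passage times}

For integers $-1\le i\le k$ with $k\ge0$, let
\[
X(i,k)=T(B(2^i),\partial B(2^k)),
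\]
so that $X(-1,k)=T_{2^k}$. Let $\cE_j$ be the set of edges that lie inside $B(2^{j+1})$ but not inside $B(2^j)$. Then $X(i,k)$ depends only on the labels in $\cE_i\cup\dots\cup\cE_{k-1}$. For $i\le j\le k$ with $j\ge0$, splitting a path at $\partial B(2^j)$ shows that
\[
D(i,j,k):=X(i,k)-X(i,j)-X(j,k)\ge0.
\]

For $j\ge j_*:=\lceil8/\alpha\rceil$, put $b_j=b(2^j)$ and $\beta_j=b_j+2^{-j}$. Then $b_j\downarrow I$ and $b_j\le a_{\lfloor\alpha j/4\rfloor}$. Consequently, for $q\in\{1,2\}$ and $N\ge j_*$,
\begin{equation}\label{eq:sums}
\sum_{j=j_*}^Nb_j^q\le(4/\alpha+1)\,\Sigma_q(2^N),\qquad\sum_{j=j_*}^N\beta_j^q\le C\,\Sigma_q(2^N).
\end{equation}
In the other direction, since $(a_k)$ is nonincreasing, for each fixed $j_1\ge1$,
\begin{equation}\label{eq:sumslow}
\sum_{j=j_1}^{N-1}a_{4j}^q\ge\tfrac14\Sigma_q(2^N)-C(j_1).
\end{equation}

\begin{lem}\label{lem:lower}
For each integer $m\ge1$ there are $c(m)>0$ and $j_1(m)$, independent of $F$, such that $\prob(X(j,j+1)\ge ma_{4j})\ge c(m)$ for all $j\ge j_1(m)$.
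\end{lem}
\begin{proof}
The annulus $B(2^{j+1})\setminus B(2^j)$ contains $m$ concentric shells of width $\lfloor2^j/m\rfloor$. By Lemma~\ref{lem:block} and independence, with probability bounded below none of them has an open crossing. The probability that some edge of $\cE_j$ has label in $(p_c,p_c+2^{-4j}]$ is at most $C2^{-j}$. Outside this event, every closed edge of $\cE_j$ has weight at least $a_{4j}$.
\end{proof}

\begin{lem}\label{lem:additive}
Suppose that $\E t_{\min}<\infty$. There is $j_0\ge j_*$ such that for $j\ge j_0$ and $-1\le i\le j\le k$,
\begin{equation}\label{eq:additive}
\|D(i,j,k)\|_4+\|X(j,j+1)\|_4\le C\beta_j.
\end{equation}
Moreover, for $j_0\le i\le k$,
\begin{equation}\label{eq:fourth}
\|X(i,k)-\E X(i,k)\|_4^2\le C\sum_{j=i}^{k-1}\beta_j^2.
\end{equation}
\end{lem}
\begin{proof}
The hypothesis gives $\prob(t_e>y)^6\le C/y$, so $\E t_e^{1/7}<\infty$. We may therefore apply Proposition~\ref{prop:glue}, and we take $r=2^{j+1}$. The sets $B(2^j)$ and $\partial B(2^{j+1})$ are themselves $r$-large, which bounds $X(j,j+1)$. If $i=j$ or $j=k$, then $D(i,j,k)=0$. Otherwise $\sigma_r(B(2^i))\le X(i,j)$ and $\sigma_r(\partial B(2^k))\le X(j,k)$, since the corresponding geodesics are $r$-large. This proves \eqref{eq:additive}.

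For $i\le j<k$, define
\begin{equation}\label{eq:U}
U_j=X(i,k)-X(i,j)-X(j+1,k)=X(j,j+1)+D(i,j,k)+D(j,j+1,k).
\end{equation}
Then $\|U_j\|_4\le C\beta_j$, and $X(i,k)-U_j$ does not depend on the labels in $\cE_j$. Reveal $\cE_i,\cE_{i+1},\dots$ in order. The martingale difference of $X(i,k)$ at $\cE_j$ equals that of $U_j$, so its $L^4$ norm is at most $2\|U_j\|_4$. The Burkholder and Minkowski inequalities give \eqref{eq:fourth}.
\end{proof}

We take $j_0$ large enough to serve both $F$ and the Bernoulli weights. From now on, $N=\lfloor\log_2n\rfloor$ and $N\ge j_0$. We record two reductions. First, by \eqref{eq:additive},
\begin{equation}\label{eq:interp}
\|T_n-T_{2^N}\|_4\le\|T_{2^{N+1}}-T_{2^N}\|_4\le C\beta_N.
\end{equation}
Second, the six coordinate half-axes give $\prob(T_R>y)\le R^6\,\prob(t_{\min}>y/R)$, as in \cite[Lemma~3.1]{CD}. So $T_R$ has as many moments as $t_{\min}$. Since $T_{2^N}=T_{2^{j_0}}+D(-1,j_0,N)+X(j_0,N)$, for $q\in\{1,2\}$ we obtain
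\begin{equation}\label{eq:start}
\E t_{\min}^q<\infty\quad\Longrightarrow\quad\sup_n\|T_n-X(j_0,N)\|_q<\infty.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:growth}}

\emph{Lower bounds.} Let $E_j=\{X(j,j+1)\ge a_{4j}\}$ and $j_1=j_1(1)$. The events $E_j$, $j\ge j_1$, are independent and have probability at least an absolute constant. Also
\begin{equation}\label{eq:lowersum}
T_n\ge\sum_{j=j_1}^{N-1}a_{4j}\mathbf 1_{E_j}.
\end{equation}
If $\sum_ka_k=\infty$, the right side is a sum of independent, uniformly bounded, nonnegative variables whose means have divergent sum. It is therefore almost surely asymptotic to its mean. With \eqref{eq:sumslow}, this proves the lower bound in \eqref{eq:order}.

\emph{The mean and the strong law.} Assume that $\E t_{\min}<\infty$. Summing \eqref{eq:interp} over scales and using \eqref{eq:sums} gives $\E T_n\le C\Sigma_1(n)$. The reverse bound follows from \eqref{eq:lowersum}, \eqref{eq:sumslow} and $\E T_n\ge\E t_{\min}>0$.

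Suppose also that $\sum_ka_k=\infty$, and let $N_i$ be the least $N$ with $\E T_{2^N}\ge i$. By \eqref{eq:interp}, $\E T_{2^{N_i}}=i+O(1)$. By Lemma~\ref{lem:additive}, the fourth central moment of $T_{2^{N_i}}-T_{2^{j_0}}$ is at most
\[
C\Sigma_2(2^{N_i})^2\le C\Sigma_1(2^{N_i})^2\le Ci^2.
\]
The Borel--Cantelli lemma gives $T_{2^{N_i}}/i\to1$ almost surely. By monotonicity, $T_n/\E T_n\to1$ almost surely. For Bernoulli weights, we have shown that
\begin{equation}\label{eq:bern}
\E T_n^\B\asymp\log n,\qquad\frac{\E T^\B_{2n}}{\E T_n^\B}\to1,\qquad\frac{T_n^\B}{\E T_n^\B}\to1\ \text{ almost surely}.
\end{equation}

\emph{Upper bounds, without moment assumptions.} Fix $\zeta\in(0,1)$. Apply Proposition~\ref{prop:compare} with $s=0$, $r=2^{\lfloor\zeta N\rfloor}$, $R=2^N$ and $M=N^2$. The error probabilities are summable in $N$. By \eqref{eq:bern}, almost surely $T^\B_{2^N}\le C_1N$ for all large $N$, with $C_1$ absolute. Hence almost surely, for all large $N$,
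\begin{equation}\label{eq:halving}
T_{2^N}\le T_{2^{\lfloor\zeta N\rfloor}}+b_{\lfloor\zeta N\rfloor}\,T^\B_{2^N}.
\end{equation}
Take $\zeta=1/2$, and let $N$ run through the powers of $2$. For large $N$,
\[
T_{2^N}-T_{2^{N/2}}\le C_1Nb_{N/2}\le4C_1\sum_{N/4<j\le N/2}b_j.
\]
Sum these bounds, and use monotonicity and \eqref{eq:sums}. We find an almost surely finite random variable $\Xi$ and an absolute constant $C_2$ such that
\begin{equation}\label{eq:asupper}
T_n\le\Xi+C_2\Sigma_1(n)\qquad\text{for all }n\ge4.
\end{equation}
This completes the proof of (a).

\emph{Universality.} By \eqref{eq:asupper}, $T_{2^{\lfloor\zeta N\rfloor}}\le\Xi+C_2a_2\zeta N$. Insert this in \eqref{eq:halving}, and use \eqref{eq:bern} and $b_j\to I$, to get
\[
\limsup_{N\to\infty}\frac{T_{2^N}}{\E T_{2^N}^\B}\le I+C\zeta\quad\text{almost surely},
\]
where $C$ does not depend on $\zeta$. On the other hand, $T_n\ge IT_n^\B$. Letting $\zeta\downarrow0$ along a sequence and interpolating with \eqref{eq:bern} proves \eqref{eq:univ}.

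Finally, suppose that $\E t_{\min}<\infty$. By \eqref{eq:additive}, $X(j_0,N)/N$ is bounded in $L^4$. By \eqref{eq:start}, $(T_n-X(j_0,N))/N\to0$ in $L^1$. So \eqref{eq:univ} also holds in $L^1$, which completes (c).\qed

\section{Variance and central limit theorem}

In this section we assume that $\E t_{\min}^2<\infty$, and we prove Theorem~\ref{thm:fluct} and Corollary~\ref{cor:p2p}.

\subsection{Order of the variance}

The upper bound $\Var T_n\le C\Sigma_2(n)$ follows from \eqref{eq:fourth}, \eqref{eq:start} and \eqref{eq:sums}.

For the lower bound, let $X=X(j_0,N)$, and let $\mathcal G_j$ be the $\sigma$-field generated by the labels in $\cE_j$. These $\sigma$-fields are independent, so
\[
\Var X\ge\sum_{j=j_0}^{N-1}\Var\bigl(\E[X\mid\mathcal G_j]\bigr).
\]
The variable $U_j$ from \eqref{eq:U}, with $i=j_0$ and $k=N$, satisfies $U_j\ge X(j,j+1)$ and $\E U_j\le C_3\beta_j$. Since $X-U_j$ is independent of $\mathcal G_j$,
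\[
\E[X\mid\mathcal G_j]-\E X=\E[U_j\mid\mathcal G_j]-\E U_j\ge X(j,j+1)-C_3\beta_j.
\]
Fix an integer $m$, and put $j_2=\max\{j_0,j_1(m)\}$. If $j\ge j_2$ and $ma_{4j}\ge2C_3\beta_j$, then Lemma~\ref{lem:lower} gives
\[
\Var\bigl(\E[X\mid\mathcal G_j]\bigr)\ge c(m)\,a_{4j}^2/4.
\]
For the other $j\ge j_2$, we have $a_{4j}^2<(2C_3/m)^2\beta_j^2$. Therefore
\[
\Var X\ge\frac{c(m)}4\sum_{j=j_2}^{N-1}\Bigl(a_{4j}^2-(2C_3/m)^2\beta_j^2\Bigr).
\]
By \eqref{eq:sums} and \eqref{eq:sumslow}, a sufficiently large $m$ gives $\Var X\ge c\Sigma_2(n)-C$. By \eqref{eq:start}, $\Var T_n$ satisfies a bound of the same form.

It remains to see that $\Var T_n\ge c$. Condition on all weights except the six at the origin. With positive probability these six are all zero, and with positive probability they are all at least $a_2$. The resulting values of $T_n$ differ by at least $a_2$. This proves the first part of \eqref{eq:var}. In particular, $\Var T_n^\B\asymp\log n$.

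\subsection{Universality of the variance}

Put $Z(i,k)=X(i,k)-IX^\B(i,k)\ge0$, and fix an integer $L\ge1$. We first show that
\begin{equation}\label{eq:blocksmall}
\max_{j\le j'\le j+L}\E Z(j,j')^2\to0\qquad\text{as }j\to\infty.
\end{equation}
By \eqref{eq:additive}, $X(j,j')$ and $X^\B(j,j')$ have $L^4$ norm at most $CL$. Apply Proposition~\ref{prop:compare} with $s=r=2^j$, $R=2^{j'}$ and $M=j$. With probability tending to one,
\[
Z(j,j')\le(b_j-I)\,X^\B(j,j').
\]
So $Z(j,j')$ tends to zero in probability. As it is bounded in $L^4$, \eqref{eq:blocksmall} follows.

Now divide $[j_0,N]$ into consecutive intervals $[j,j']$ of length $L$, the last possibly shorter. The variable $Z(j_0,j)+Z(j',N)$ does not depend on $\cE_j\cup\dots\cup\cE_{j'-1}$. By \eqref{eq:additive}, applied to both sets of weights,
\[
\bigl\|Z(j_0,N)-Z(j_0,j)-Z(j',N)\bigr\|_2\le\|Z(j,j')\|_2+C,
\]
where $C$ does not depend on $L$. The Efron--Stein inequality, applied to these blocks of edges, gives
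\[
\Var Z(j_0,N)\le\sum_{[j,j']}\bigl(2\,\E Z(j,j')^2+2C^2\bigr).
\]
By \eqref{eq:blocksmall}, $\limsup_N\Var Z(j_0,N)/N\le2C^2/L$. Since $L$ is arbitrary, \eqref{eq:start} gives $\Var(T_n-IT_n^\B)=o(\log n)$. Hence
\[
\sqrt{\Var T_n}=I\sqrt{\Var T_n^\B}+o\bigl(\sqrt{\log n}\bigr),
\]
which proves the second part of \eqref{eq:var}.

\subsection{Limit theorems}

Suppose first that $\sum_ka_k^2<\infty$. For $j_0\le i\le N$, write
\[
T_n-T_{2^i}=(T_n-T_{2^N})+D(-1,i,N)+X(i,N).
\]
By Lemma~\ref{lem:additive} and \eqref{eq:interp}, its variance is at most $C\sum_{j\ge i}\beta_j^2$. This tends to zero as $i\to\infty$, so $T_n-\E T_n$ is Cauchy in $L^2$.

Suppose now that $\sum_ka_k^2=\infty$. Put $v=\Var T_n$, which tends to infinity, and $M=\lceil v^{1/4}\rceil$. By \eqref{eq:sums} and \eqref{eq:var}, $\sum_{j=j_0}^{N-1}\beta_j^2\le Cv$. The $\beta_j$ are bounded, so we can choose $j_0=k_0\le k_1\le\dots\le k_M=N$ such that
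\[
\sum_{j=k_{i-1}}^{k_i-1}\beta_j^2\le Cv/M\qquad\text{for }1\le i\le M.
\]
The variables $X_i=X(k_{i-1},k_i)$ are independent, and
\[
T_n-\sum_{i=1}^MX_i=(T_n-T_{2^N})+T_{2^{j_0}}+\sum_{i=1}^MD(-1,k_{i-1},k_i).
\]
The right side has $L^2$ norm $O(M)=o(\sqrt v)$. In particular, $\sum_i\Var X_i\sim v$. By \eqref{eq:fourth},
\[
\sum_{i=1}^M\E(X_i-\E X_i)^4\le CM(v/M)^2=o(v^2).
\]
Lyapunov's central limit theorem now gives \eqref{eq:clt}. This completes the proof of Theorem~\ref{thm:fluct}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:p2p}]
Let $n=\lfloor|x|/3\rfloor$ and $T_n'=T(x,\partial B(x,n))$. The variables $T_n$ and $T_n'$ are independent and have the same law, and $T(0,x)\ge T_n+T_n'$. With $r=2|x|$ and $|x|$ large, we have $\sigma_r(\{0\})\le T_n$ and $\sigma_r(\{x\})\le T_n'$. By Proposition~\ref{prop:glue}, $T(0,x)-T_n-T_n'$ is bounded in $L^4$. By \eqref{eq:interp}, so is $T_{|x|}-T_n$. The assertions now follow from Theorem~\ref{thm:fluct}.
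\end{proof}

\end{document}
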